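\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\AdS}{\mathbb{A}\mathrm{d}\mathbb{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ar}{\mathcal A}
\newcommand{\Nb}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Minkowski problem in Anti-de Sitter space]{The Minkowski problem in Anti-de Sitter space and a measurable earthquake theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Minkowski problem in Anti-de Sitter $(2+1)$-space, with the left projection as Gauss map. Given a weakly acausal curve at infinity, other than a 1-step or a 2-step curve, the past-convex surfaces which span it are in bijection with the measurable functions from a convex domain of the hyperbolic plane to $[0,1]$. No regularity or growth condition is imposed.

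We deduce a classification of the fields of isometries of the hyperbolic plane which satisfy Thurston's separation axiom for earthquakes, when no lamination is required. For every orientation-preserving homeomorphism of the circle and every measurable function $\theta:\Hyp^2\to[0,\pi]$, exactly one such field extends the homeomorphism and has angle $\theta$. Left earthquakes, landslides and right earthquakes correspond to the constant functions.
\end{abstract}

\maketitle

\section{Introduction}

Mess \cite{Mess} discovered that a convex surface in Anti-de Sitter space $\AdS^3$ has two projections $\pi_l,\pi_r$ to the hyperbolic plane, and that $\pi_r\circ\pi_l^{-1}$ is an earthquake when the surface is pleated. This leads to a proof of Thurston's theorem \cite{Thu} that every orientation-preserving homeomorphism of the circle extends to a left earthquake; see \cite{BB,DS}. Other classes of surfaces give other area-preserving maps. Polyhedral surfaces give the flippable tilings of Fillastre and Schlenker \cite{FS}. Surfaces of constant curvature $K<-1$ give the landslides of \cite{BMS}, which include the minimal Lagrangian maps studied in \cite{BSc}. Bonsante and Seppi \cite{BS} constructed $K$-surfaces spanning any non-degenerate weakly acausal curve, and proved uniqueness when the curve is the graph of a quasisymmetric homeomorphism.

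In this paper we classify \emph{all} the convex surfaces which span a given curve, and hence all the maps which arise from them. The parameter is an arbitrary measurable function, much as a quasiconformal map is determined by a measurable Beltrami coefficient.

\subsection*{The Minkowski problem}
The classical Minkowski problem asks to recover a convex surface from the push-forward of its area by the Gauss map. In flat Lorentzian geometry it has been studied in \cite{Li,GJS,BBZ,BF,BS17,BSS}. In a curved space one first needs a Gauss map. Since $\AdS^3$ is a Lie group, there is a natural one, obtained by translating the unit normal to the identity, and this is precisely $\pi_l$. Gauss maps of this kind are well known in Riemannian Lie groups, see for instance \cite{GM}. The Minkowski problem in the three-sphere, the compact counterpart of $\AdS^3$, is the subject of the recent preprint \cite{S3}.

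Let $\Gamma$ be a weakly acausal curve in $\partial\AdS^3=\partial\Hyp^2\times\partial\Hyp^2$. We call $\Gamma$ \emph{admissible} unless it is a 1-step or a 2-step curve, that is, a union of two or four null segments. Each maximal horizontal segment $I\times\{\eta\}$ of $\Gamma$ determines a closed half-plane of $\Hyp^2$ with ideal boundary $I$. Let $\Omega_l(\Gamma)$ be the complement of these half-planes. It is a nonempty convex domain when $\Gamma$ is admissible, and it is all of $\Hyp^2$ when $\Gamma$ is the graph of a homeomorphism.

Let $S$ be a past-convex surface with $\partial S=\Gamma$. It may have faces, edges, vertices and lightlike parts. Its \emph{area measure} $\mu_S$ is the push-forward of its area by $\pi_l$. Our main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be an admissible curve. The area measure of a past-convex surface $S$ with $\partial S=\Gamma$ is concentrated on $\Omega_l(\Gamma)$, and has a density $f_S$ with respect to the hyperbolic area. The map $S\mapsto f_S$ is a homeomorphism from the space of these surfaces onto
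$$\{f\in L^\infty(\Omega_l(\Gamma)):0\le f\le1\}\,,$$
endowed with the weak* topology. If $f_S\ge f_{S'}$, then $S$ lies weakly in the past of $S'$.
\end{theorem}

Where $S$ is smooth and spacelike, its curvature is $K=-1/(f_S\circ\pi_l)$. Thus the constants in $(0,1)$ give the $K$-surfaces of \cite{BS}. The constants $1$ and $0$ give the future boundaries of the convex hull and of the domain of dependence of $\Gamma$. For a polyhedral surface, $f_S$ is a characteristic function.

The regularity of the solution is a local matter.

\begin{theorem}\label{regular}
Suppose that $f_S$ is locally bounded away from $0$ and $1$ on an open set $O\subseteq\Omega_l(\Gamma)$. Then the part of $S$ which projects to $O$ is a strictly convex spacelike $C^1$ surface, open in $S$, and $\pi_l$ maps it homeomorphically onto $O$. It is $C^2$ if $f_S$ is locally H\"older on $O$, and smooth if $f_S$ is smooth on $O$.
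\end{theorem}

Since the set of data in Theorem \ref{main} is compact and convex, a fixed point argument solves the general problem of prescribed curvature, without any barrier.

\begin{cor}\label{plateau}
Let $\Gamma$ be admissible, and let $K<-1$ be any smooth function on the bundle of future unit timelike vectors of $\AdS^3$. There is a past-convex surface with boundary $\Gamma$ whose part projecting to $\Omega_l(\Gamma)$ is smooth, and has curvature $K(p,N)$ at the point $p$ with normal $N$.
\end{cor}

We briefly describe the proof of Theorem \ref{main}. A point of $\Hyp^2$ acts on $\R^{2,2}$ as a skew-adjoint complex structure. Finding a support plane with given left projection thus amounts to solving a skew-symmetric game, which is done by the minimax theorem. For uniqueness, we move one of two solutions by a right translation, which preserves $\mu_S$, and compare the areas of the two pieces that the surfaces cut from each other. These pieces need not be compact when $\Gamma$ contains null segments. The key point is that their areas are still finite, and this is proved using both projections. Existence follows from a version of Perron's method.

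\subsection*{Earthquakes without laminations}
In Thurston's definition \cite{Thu}, a left earthquake assigns an isometry to each stratum of a geodesic lamination. The isometries of two strata must differ by a translation to the left, along an axis which weakly separates the strata. We keep this axiom and discard the lamination.

\begin{defi}\label{slide}
A \emph{slide} is a family $(E_x)_{x\in\Hyp^2}$ in $\SL(2,\R)$ with the following property. For all $x,x'$, the matrix $E_x^{-1}E_{x'}$ is either the identity, or is hyperbolic with positive trace, has an axis which weakly separates $x$ from $x'$, and translates to the left as seen from the side of $x$. The \emph{associated map} is $\Phi(x)=E_x\cdot x$. The slide \emph{extends} $\phi:\partial\Hyp^2\to\partial\Hyp^2$ if $\Phi(x)\to\phi(\xi)$ whenever $x\to\xi\in\partial\Hyp^2$.
\end{defi}

We identify slides which agree almost everywhere, up to a global sign. Where $\Phi$ is differentiable, let $b_x$ be the endomorphism of $T_x\Hyp^2$ given by the differential of $E_x^{-1}\circ\Phi$ at $x$. In the smooth case this is the tensor $b$ in the representation formula of \cite{BS}.

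\begin{theorem}\label{quake}
Let $\phi$ be an orientation-preserving homeomorphism of $\partial\Hyp^2$.
\begin{enumerate}
\item For every slide extending $\phi$, the map $\Phi$ is area-preserving and differentiable almost everywhere, with $\det b=1$ and $\tr b=2\cos\theta$ for a measurable function $\theta:\Hyp^2\to[0,\pi]$, called the angle of the slide.
\item Every measurable $\theta:\Hyp^2\to[0,\pi]$ is the angle of exactly one slide extending $\phi$.
\item If $\theta$ is locally bounded away from $0$ and $\pi$, then $\Phi$ is a homeomorphism, and it is a diffeomorphism if $\theta$ is also smooth.
\item If $\phi$ is quasisymmetric and $\theta$ is uniformly H\"older, with values in a compact subset of $(0,\pi)$, then $\Phi$ is bi-Lipschitz.
\end{enumerate}
\end{theorem}

The two classifications are related by $f=\cos^2(\theta/2)$. For $\theta\equiv0$ and $\theta\equiv\pi$, the map $\Phi$ is respectively the left and the right earthquake extending $\phi$. The other constants give landslides, and $\theta\equiv\pi/2$ gives a minimal Lagrangian map. Uniqueness implies equivariance, so we obtain:

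\begin{cor}\label{closed}
Let $\phi$ conjugate the holonomies of two hyperbolic metrics $h_l,h_r$ on a closed surface $\Sigma$. The invariant past-convex surfaces with boundary $gr(\phi)$, and the equivariant slides extending $\phi$, are parameterized by the measurable functions $(\Sigma,h_l)\to[0,\pi]$, up to null sets.
\end{cor}

Finally, continuity in the weak* topology shows that a landslide is a fine mixture of the two earthquake regimes $\theta=0$ and $\theta=\pi$. For minimal Lagrangian maps the proportions are equal.

\begin{cor}\label{mix}
Fix $\phi$ as in Theorem \ref{quake} and a constant $\theta\in(0,\pi)$. Let $Z_k\subset\Hyp^2$ be measurable sets whose characteristic functions converge weak* to $\cos^2(\theta/2)$. Consider the slides extending $\phi$ with angle $0$ on $Z_k$ and $\pi$ elsewhere. Their associated maps converge locally uniformly to a $\theta$-landslide extending $\phi$.
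\end{cor}

\subsection*{Organization of the paper}
Section \ref{prelim} fixes the models and the notion of convex surface. Section \ref{proj} studies the two projections, and Section \ref{measure} the area measure. The uniqueness and existence parts of Theorem \ref{main} are proved in Sections \ref{comparison} and \ref{existence}. Section \ref{regularity} proves Theorem \ref{regular} and Corollary \ref{plateau}. Section \ref{slides} contains the results on slides.

\section{Anti-de Sitter space and convex surfaces}\label{prelim}

We refer to \cite{survey} for the standard facts recalled in this section.

\subsection{The matrix model and the conformal model}
Let $V$ be the algebra of real $2\times2$ matrices, with the quadratic form $\la q,q\ra=-\det q$. We identify $\R^2$ with $\C$ and write $q=(z,w)$ for the map $\tau\mapsto w\tau+z\bar\tau$, so that $\la q,q\ra=|z|^2-|w|^2$. The Euclidean norm is denoted by $|q|$. The quadric $\la q,q\ra=-1$ is $\SL(2,\R)$, the double cover of $\AdS^3$. Left and right multiplications by its elements are isometries of $V$.

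We realize the hyperbolic plane as
$$\Hyp^2=\{(z,i\sqrt{1+|z|^2}):z\in\C\}\subset V\,,$$
on which $\SL(2,\R)$ acts by conjugation. Every $x\in\Hyp^2$ satisfies $x^2=-1$. Hence left and right multiplication by $x$ are skew-adjoint. We orient $\Hyp^2$ so that $e^{sx}=\cos s+x\sin s$ acts as the positive rotation of angle $2s$ around $x$. A sequence $x_k$ converges to $\xi\in\partial\Hyp^2=\R\mathrm P^1$ when $x_k/|x_k|$ converges to a nilpotent matrix with kernel and image $\xi$.

We work in the universal cover $X$ of $\AdS^3$, and use the same letter for a point of $X$ and for its image in $V$. Let $D=\{(m,h)\in\C\times\R:|m|^2+h^2=1,\ h>0\}$ be the round hemisphere. Then $X=D\times\R$, the covering map is $(m,t)\mapsto h^{-1}(m,e^{it})$, and the metric is $h^{-2}(g_D-dt^2)$. The words ``above'' and ``below'' refer to $t$, which increases towards the future.

A boundary point $(m,t)$ of $\overline X=\overline D\times\R$ is represented by the null vector $(m,e^{it})$. This is a matrix of rank one. Its image and its kernel give the corresponding point of $\partial\AdS^3=\partial\Hyp^2\times\partial\Hyp^2$. Left and right multiplication by $(0,e^{is})$ act on $\overline X$ respectively by
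\begin{equation}\label{rotations}
(m,t)\mapsto(e^{is}m,t+s)\,,\qquad (m,t)\mapsto(e^{-is}m,t+s)\,.
\end{equation}

A \emph{weakly acausal curve} is the graph $\Gamma$ of a 1-Lipschitz function $\gamma$ on $\partial D=\R/2\pi\mathbb Z$. By \eqref{rotations}, its segments of slope $1$ are horizontal in $\partial\Hyp^2\times\partial\Hyp^2$, and those of slope $-1$ are vertical. It projects injectively to $\partial\AdS^3$ unless it is a 1-step curve. The graph of an orientation-preserving homeomorphism lifts to such a curve, uniquely up to deck transformations. We define $\Omega_r(\Gamma)$ like $\Omega_l(\Gamma)$, using vertical segments.

An \emph{achronal surface} is the graph of a 1-Lipschitz function $u:\overline D\to\R$. This class is invariant under isometries, and a complete timelike geodesic meets such a surface exactly once. If two of its points lie over points at spherical distance $d$, then
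\begin{equation}\label{negative}
\la(m,e^{it}),(m',e^{it'})\ra=\cos d-\cos(t-t')-hh'\le-hh'\,.
\end{equation}
The area of the graph over a measurable set $U\subseteq D$ is
$$\Ar_U(u)=\int_U h^{-2}\sqrt{1-|Du|^2}\,.$$

\subsection{Frames and support planes}
A \emph{frame} is a pair $(p,N)$, where $p\in X$ and $N$ is a future unit timelike vector at $p$. Its left and right projections are the points
$$x=\pi_l(p,N)=Np^{-1}\,,\qquad y=\pi_r(p,N)=p^{-1}N$$
of $\Hyp^2$. Thus $N=xp=py$. Right translations preserve $\pi_l$. An isometry takes any frame to the \emph{standard frame}, for which $p=(0,1)$ is the pole of $D$ at time $0$, and $N=(0,i)$.

Let $T_{p,N}:\overline X\to\R$ be the continuous determination of
$$T_{p,N}(q)=\arg\big(-\la q,p\ra-i\la q,N\ra\big)$$
which vanishes at $p$. For the standard frame this is the function $t$. We have $T_{p,N}(e^{sx}q)=T_{p,N}(qe^{sy})=T_{p,N}(q)+s$. Moreover,
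\begin{equation}\label{skew}
\pi_l(p,N)=\pi_l(p',N')\quad\Longrightarrow\quad T_{p,N}(p')=-T_{p',N'}(p)\,.
\end{equation}
Indeed, $\la p',xp\ra=-\la p,xp'\ra$, so the two complex numbers are conjugate, and both arguments are continuous in $(p,p')$ and vanish for $p=p'$.

The level set $\{T_{p,N}=0\}$ is the totally geodesic spacelike plane orthogonal to $N$ at $p$. These planes are the graphs of the \emph{plane functions} $c+\arcsin(e\cdot m)$, with $c\in\R$, $e\in\C$ and $|e|<1$. For $|e|=1$ one obtains the lightlike planes.

\begin{defi}
An achronal surface $S$, or the function $u$ of which it is the graph, is \emph{past-convex} if $u$ is the infimum of a family of plane functions. Its boundary $\partial S$ is the graph of $u|_{\partial D}$. A \emph{support frame} is a frame $(p,N)$ with $p\in S$ and $T_{p,N}\le0$ on $S$. The set of support frames is denoted by $\Nb(S)$.
\end{defi}

Surfaces are topologized by uniform convergence of $u$. An achronal surface through $p$ satisfies $|T_{p,N}|\le\pi/2$, with strict inequality in $X$, as one sees in the standard frame. So a support frame satisfies
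\begin{equation}\label{quadrant}
-\pi/2\le T_{p,N}(q)\le0\,,\qquad \la q,p\ra\le0\,,\qquad\la q,N\ra\ge0\qquad(q\in S)\,.
\end{equation}

\begin{lemma}\label{limits}
If past-convex functions $u_k$ converge uniformly to $u$, then $u$ is past-convex and $Du_k\to Du$ almost everywhere. The past-convex surfaces with a given boundary form a compact set.
\end{lemma}
\begin{proof}
Adding $\sup|u-u_k|$ to the plane functions which define $u_k$, for all $k$, we get a family with infimum $u$. Compactness then follows from the Ascoli--Arzel\`a Theorem. Let $m\in D$ be a point where $u$ and all $u_k$ are differentiable. Each $u_k$ is touched from above at $m$ by a spacelike or lightlike plane. Any limit of these planes touches $u$ from above at $m$, hence has gradient $Du(m)$ there.
\end{proof}

\subsection{Affine charts}
Let $S$ be past-convex and let $(p,N)$ be any frame with $p\in S$. Move it to the standard frame. The \emph{chart at $(p,N)$} is the region $|t|<\pi/2$, with coordinates
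$$(\zeta,s)=(z,\operatorname{Im}w)/\operatorname{Re}w\,.$$
It contains $S\cap X$, and geodesics are straight lines in it. The vertical lines over $|\zeta|<1$ are timelike and cross $S$. Over the unit disc, $S$ is therefore a graph $s=-v(\zeta)$, with $v(0)=0$.

\begin{lemma}\label{segment}
The segment between two points of $S\cap X$ lies in $X$, weakly below $S$. Consequently $v$ is convex, and an affine plane which supports the graph of $-v$ lies weakly above all of $S\cap X$.
\end{lemma}
\begin{proof}
The segment lies in $X$ by \eqref{negative}. If one of its points were strictly above $S$, it would be strictly above a spacelike plane lying weakly above $S$. The segment would then meet this plane twice without being contained in it, which is impossible. For the last claim, suppose that $q\in S$ is strictly above the affine plane. The segment from the point of contact to $q$ would then start strictly above $S$.
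\end{proof}

Hence the support frames over $|\zeta|<1$ correspond to the pairs $(\zeta,\kappa)$ such that $\kappa\in\partial v(\zeta)$ and $|\kappa|^2<1+(v^*)^2$, where $v^*=\kappa\cdot\zeta-v(\zeta)$. Explicitly,
\begin{equation}\label{pN}
p=\lambda\,(\zeta,1-iv)\,,\qquad N=\lambda^*(-\kappa,i-v^*)\,,
\end{equation}
with $\lambda=(1+v^2-|\zeta|^2)^{-1/2}$ and $\lambda^*=(1+(v^*)^2-|\kappa|^2)^{-1/2}$.

\section{Left and right projections of a convex surface}\label{proj}

Every statement of this section has a counterpart with left and right exchanged, and with the same proof. Let $\widehat\Gamma\subset V$ be the set of positive multiples of the vectors representing the points of $\Gamma$. Any two vectors of $\widehat\Gamma$ have nonpositive product, by \eqref{negative}.

\begin{lemma}\label{null}
Let $q\neq0$ be a null vector with $\la q,\cdot\ra\le0$ on $\widehat\Gamma$. Then $q\in\widehat\Gamma$. If moreover $\la xq,\cdot\ra\ge0$ on $\widehat\Gamma$ for some $x\in\Hyp^2$, then $x\notin\Omega_l(\Gamma)$.
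\end{lemma}
\begin{proof}
Up to scale, $q=(e^{ia},e^{it})$. Its product with $(e^{ia},e^{i\gamma(a)})$ is $1-\cos(t-\gamma(a))$, so the two vectors are equal. In the second situation, this applies to $e^{-sx}q$ for all $s\in[0,\pi/2]$. These vectors describe a horizontal segment of $\Gamma$, whose first coordinate makes a half turn around $x$.
\end{proof}

Call a frame \emph{compatible} with $\Gamma$ if $-\pi/2\le T_{p,N}\le0$ on $\Gamma$. Then $p$ and $-N$ have nonpositive product with $\widehat\Gamma$. By \eqref{quadrant}, the support frames of $S$ are compatible with $\partial S$.

\begin{lemma}\label{infinity}
Let $\Gamma_k\to\Gamma$ be weakly acausal curves. Let $(p_k,N_k)$ be frames compatible with $\Gamma_k$, with projections $x_k$ and $y_k$.
\begin{enumerate}
\item If $x_k\to x\in\Omega_l(\Gamma)$, then the frames stay in a compact set.
\item If $x_k\to\xi$ and $y_k\to\eta$, with $\xi,\eta\in\partial\Hyp^2$, then $\widehat\Gamma$ contains a matrix with image $\xi$ and kernel $\eta$. It can be chosen in terms of the frames alone.
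\item The point $x_k$ does not lie in the open half-plane determined by a horizontal segment of $\Gamma_k$, and $\Gamma_k$ is not a 1-step curve.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $|p_k|\to\infty$ along a subsequence, a limit $q$ of $p_k/|p_k|$ contradicts Lemma \ref{null}. So $p_k$ and $N_k=x_kp_k$ are bounded in $V$, and compatibility bounds the lifts to $X$.

(2) Let $q_k$ be whichever of $p_k$ and $-N_k$ has the larger norm. Up to sign, $x_kq_k$ and $q_ky_k$ are both equal to the other one, so their norms are at most $|q_k|$. Let $q$, $n_\xi$, $n_\eta$ be limits of $q_k/|q_k|$, $x_k/|x_k|$, $y_k/|y_k|$ along a subsequence. Then $n_\xi q=0$ and $qn_\eta=0$. Hence $q$ has image $\xi$ and kernel $\eta$, and it lies in $\widehat\Gamma$ by Lemma \ref{null}.

(3) Otherwise $\Gamma_k$ contains a path $s\mapsto e^{sx_k}q$ defined on an interval of length greater than $\pi/2$. Along it, $T_{p_k,N_k}$ varies by more than $\pi/2$.
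\end{proof}

The second part of the next proposition extends the injectivity of the projections, which is known for differentiable surfaces \cite[Lemma 4.2]{BS} and for polyhedra \cite{FS}.

\begin{prop}\label{onto}
Let $S$ be past-convex, with admissible boundary $\Gamma$. Every $x\in\Omega_l(\Gamma)$ is the left projection of a support frame. If two distinct support frames $(p,N)$, $(p',N')$ have the same left projection $x$, then the segment $[p,p']$ lies in $S$ and in both support planes, and $(q,xq)$ is a support frame for every $q\in[p,p']$.
\end{prop}
\begin{proof}
Let $Q=\{(m,e^{iu(m)}):m\in\overline D\}$, a compact subset of $V$. The bilinear form $\la q,xr\ra$ is skew-symmetric. By von Neumann's minimax theorem on the convex hull of $Q$, there is a convex combination $r=\sum c_jq_j$, with $c_j>0$ and $q_j\in Q$, such that $\la q,xr\ra\ge0$ for all $q\in Q$. By \eqref{negative}, we also have $\la q,r\ra\le0$ on $Q$, and $\la r,r\ra\le0$.

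If $r=0$, then $\la q_1,\cdot\ra$ vanishes on $Q$, since all the products are nonpositive. Then $\Gamma$ bounds a lightlike plane, so it is a 1-step curve. Lemma \ref{null} excludes that $r$ is a nonzero null vector. Hence $r$ is a positive multiple of some $p\in\SL(2,\R)$. Put $N=xp$. By the two inequalities above and the connectedness of $S$, we can lift $p$ to $X$ so that $-\pi/2\le T_{p,N}\le0$ on $S$.

It remains to see that $p\in S$. The geodesic through $p$ with velocity $N$ meets $S$ at a point $p_0=e^{-\tau x}p$, with $\tau\in[0,\pi/2]$. In the chart at $(p_0,xp_0)$, take $\kappa\in\partial v(0)$. By Lemma \ref{segment}, the vector $(-\kappa,i)$ has nonnegative product with all points of $S$, hence with $p=(0,e^{i\tau})$. This gives $-\sin\tau\ge0$, so $\tau=0$.

For the second part, \eqref{skew} and \eqref{quadrant} give $T_{p,N}(p')=T_{p',N'}(p)=0$. Thus $[p,p']$ lies in both planes, and then in $S$ by Lemma \ref{segment}. For $q\in[p,p']$, the vector $xq$ is a nonnegative combination of $N$ and $N'$. So $\la\cdot,xq\ra\ge0$ on $S$, and $(q,xq)$ is a support frame.
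\end{proof}

\section{The area measure}\label{measure}

Let $S$ be past-convex, with admissible boundary $\Gamma$. We parameterize $\Nb(S)$ by the method of Minty and Moreau \cite{Minty,Moreau}. In a chart, restrict $v$ to a closed disc of radius less than $1$ centered at $0$, and set
\begin{equation}\label{moreau}
M(\omega)=\min_\zeta\Big(v(\zeta)+\tfrac12|\omega-\zeta|^2\Big)\,.
\end{equation}
The function $M$ is convex and $C^{1,1}$. The formulas $\kappa=DM(\omega)$ and $\zeta=\omega-\kappa$ give a bi-Lipschitz parameterization of the graph of $\partial v$. Thus $\Nb(S)$ is a Lipschitz surface. For almost every $\omega$, the map $DM$ has a symmetric derivative $A$, with $0\le A\le I$. We call these points \emph{regular}. At a regular point,
$$d\zeta=(I-A)\,d\omega\,,\qquad d\kappa=A\,d\omega\,,\qquad dv=\kappa\cdot d\zeta\,.$$

By \eqref{pN}, the differentials $dp$ and $dN$ take values in the Euclidean plane $\Pi=\{p,N\}^\perp$, and
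\begin{equation}\label{second}
\la dp(e),dN(e')\ra=-\lambda\lambda^*\,(I-A)e\cdot Ae'\,.
\end{equation}
Their absolute Jacobians, as maps to $\Pi$, are
\begin{equation}\label{J}
J=G\det(I-A)\,,\qquad J^*=G^*\det A\,,
\end{equation}
where $G=\lambda^3/\lambda^*$ and $G^*=(\lambda^*)^3/\lambda$; compare \cite[Proposition 8.1]{BS}. We only use that $G$ and $G^*$ are smooth positive functions of $(\zeta,v,\kappa)$.

The measures $\alpha=J\,d\omega$ and $\alpha^*=J^*d\omega$ on $\Nb(S)$ do not depend on the chart. Almost every point of $S$ has a single support plane, and those where it is lightlike carry no area. So, by the area formula, the $\alpha$-measure of a set of frames is the area of the set of their base points. The area measure of $S$ is therefore $\mu_S=(\pi_l)_*\alpha$.

For smooth surfaces, the Jacobian in the next proof was computed in \cite{KS}.

\begin{prop}\label{jacobian}
Almost every $x\in\Omega_l(\Gamma)$ is the left projection of exactly one support frame. The measures $(\pi_l)_*(\alpha+\alpha^*)$ and $(\pi_r)_*(\alpha+\alpha^*)$ are the hyperbolic areas of $\Omega_l(\Gamma)$ and $\Omega_r(\Gamma)$. In particular $\mu_S$ has a density $f_S$, given by
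\begin{equation}\label{density}
f_S\circ\pi_l=\frac{J}{J+J^*}\qquad(\alpha+\alpha^*)\text{-almost everywhere.}
\end{equation}
\end{prop}
\begin{proof}
Left multiplication by $x$ restricts to a quarter turn $R$ of $\Pi$. For $e\in\Pi$, the matrix $ep^{-1}$ is orthogonal to $1$ and to $x$, so it anticommutes with $x$, and $ey=-Re$. Differentiating $x=Np^{-1}$ and $y=p^{-1}N$, we get
\begin{equation}\label{dxdy}
dx=(dN-R\,dp)\,p^{-1}\,,\qquad dy=p^{-1}(dN+R\,dp)\,.
\end{equation}
Since the form \eqref{second} is symmetric, $\det(dN\pm R\,dp)=\det dp+\det dN$. Since it is semidefinite, $\det dp\cdot\det dN\ge0$. So both projections have absolute Jacobian $J+J^*$.

By the area formula, almost every fibre of $\pi_l$ is countable, hence has at most one point by Proposition \ref{onto}. By the same proposition and Lemma \ref{infinity}(3), the image of $\pi_l$ contains $\Omega_l(\Gamma)$, and is contained in the union of $\Omega_l(\Gamma)$ and countably many geodesics. The area formula now gives the statement for $\pi_l$. The case of $\pi_r$ is the same.
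\end{proof}

Where $S$ is smooth and spacelike, with shape operator $B$ and curvature $K$, Equation \eqref{density} reads
\begin{equation}\label{smooth}
f_S\circ\pi_l=\frac{G}{G+G^*\det D^2v}=\frac1{1+\det B}=-\frac1K\,.
\end{equation}

\begin{prop}\label{continuity}
Let $S_k\to S$ be past-convex surfaces with admissible boundaries. Then $\int\psi\,d\mu_{S_k}\to\int\psi\,d\mu_S$ for every continuous $\psi$ with compact support in $\Omega_l(\partial S)$.
\end{prop}
\begin{proof}
We have
$$\int\psi\,d\mu_{S_k}=\int_D\psi(x_k(m))\,h^{-2}\sqrt{1-|Du_k|^2}\,,$$
where $x_k(m)$ is the left projection of the tangent frame over $m$, and the integrand is zero where $|Du_k|=1$. By Lemma \ref{infinity}(1), for large $k$ the integrands vanish outside a fixed compact subset of $D$, so they are uniformly bounded. By Lemma \ref{limits} they converge almost everywhere to the integrand for $S$. This includes the points where $|Du|=1$, at which the square root tends to zero.
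\end{proof}

\section{A comparison principle}\label{comparison}

We first show that a past-convex surface maximizes area among the surfaces in its future.

\begin{lemma}\label{area}
Let $u$ be past-convex, let $g:\overline D\to\R$ be 1-Lipschitz with $g\le u$ on $\partial D$, and let $U=\{g>u\}$. Then $\Ar_U(g)\le\Ar_U(u)$.
\end{lemma}
\begin{proof}
Suppose first that $u$ is a plane function and that $U$ is relatively compact in $D$. Put $W=\sqrt{1-|Du|^2}$. By concavity,
$$\sqrt{1-|Dg|^2}\le W-W^{-1}Du\cdot D(g-u)\,.$$
A plane has zero mean curvature, that is, $\operatorname{div}(h^{-2}W^{-1}Du)=0$. Multiplying the inequality by $h^{-2}$ and integrating over $U$ gives the claim.

In general, write $u=\inf_j\ell_j$ for a sequence of plane functions, and put $u_k=\min_{j\le k}\ell_j$. For $\delta>0$, the set $U_\delta=\{g-\delta>u\}$ is relatively compact in $D$. Cutting $g-\delta$ successively by $\ell_1,\dots,\ell_k$, we obtain from the first case
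$$\Ar_{U_\delta}(g)\le\Ar_{U_\delta}\big(\min(g-\delta,u_k)\big)\,.$$
The right-hand side tends to $\Ar_{U_\delta}(u)$ by Lemma \ref{limits}. Now let $\delta\to0$.
\end{proof}

\begin{theorem}\label{compare}
Let $S$ and $S'$ be past-convex surfaces with the same admissible boundary $\Gamma$, which are the graphs of $u$ and $u'$. If $f_S\ge f_{S'}$, then $u\le u'$.
\end{theorem}
\begin{proof}
Choose $\epsilon\in(0,\pi)$ different from the lengths of the countably many maximal intervals on which $\gamma$ has slope $-1$. Let $S_\epsilon$ be the right translate of $S$ by $(0,e^{-i\epsilon})$, and let $\Gamma_\epsilon$ be its boundary. Then $\mu_{S_\epsilon}=\mu_S$. By \eqref{rotations}, $S_\epsilon$ is the graph of
$$u_\epsilon(m)=u(e^{-i\epsilon}m)-\epsilon\,,\qquad\text{and}\qquad u-2\epsilon\le u_\epsilon\le u\,.$$
The open set $U=\{u_\epsilon>u'\}$ is thus contained in $D$. It suffices to show that it is empty, and then let $\epsilon\to0$. Let $F\subseteq\Nb(S')$ be the set of support frames based over $U$.

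\emph{Step 1: The area $\Ar_U(u')$ is finite.}
A frame of $F$ is compatible with $\Gamma$. It is also compatible with $\Gamma_\epsilon$, because it supports the graph of $\min(u_\epsilon,u')$. We claim that there is a ball of $\Hyp^2$ which contains at least one of the two projections of each frame of $F$. By Proposition \ref{jacobian}, $\Ar_U(u')$ is then at most twice the area of this ball.

If the claim fails, there are frames in $F$ with $x_k\to\xi$ and $y_k\to\eta$ in $\partial\Hyp^2$. By Lemma \ref{infinity}(2), $\widehat\Gamma$ and $\widehat\Gamma_\epsilon$ have a common vector $(e^{ia},e^{it})$, with kernel $\eta$. Since $2\epsilon<2\pi$, this implies $\gamma(a)=\gamma(a-\epsilon)-\epsilon$. So $\gamma$ has slope $-1$ on $[a-\epsilon,a]$. By the choice of $\epsilon$, it has slope $-1$ on a strictly larger interval $[a_0,a_1]$.

If $a<a_1$, the common point is interior to a vertical segment of $\Gamma$. If $a_0<a-\epsilon$, it is interior to the vertical segment of $\Gamma_\epsilon$ over $[a_0+\epsilon,a_1+\epsilon]$. In both cases $y_k$ eventually lies in the open half-plane determined by that segment. This contradicts the right-hand version of Lemma \ref{infinity}(3).

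\emph{Step 2: We have $\Ar_U(u')\le\Ar_U(u_\epsilon)$.}
Let $Z=\pi_l(F)$, a $\sigma$-compact set. Suppose that a support frame $(p_1,N_1)$ of $S_\epsilon$ has the same left projection as some $(p,N)\in F$. As $p$ is strictly below $S_\epsilon$, we have $T_{p_1,N_1}(p)<0$. By \eqref{skew}, $T_{p,N}(p_1)>0$. Hence $p_1$ is strictly above $S'$, that is, it lies over $U$. Therefore
$$\Ar_U(u')\le\mu_{S'}(Z)\le\mu_S(Z)=\mu_{S_\epsilon}(Z)\le\Ar_U(u_\epsilon)\,.$$

\emph{Step 3: The set $U$ is empty.}
Let $g=(u'+u_\epsilon)/2$. By Lemma \ref{area}, concavity of the integrand, and Step 2,
$$\Ar_U(u')\ge\Ar_U(g)\ge\tfrac12\big(\Ar_U(u')+\Ar_U(u_\epsilon)\big)\ge\Ar_U(u')\,.$$
All these quantities are equal, and they are finite by Step 1. The function $\sqrt{1-|\cdot|^2}$ is strictly concave on the closed unit disc, so $Du_\epsilon=Du'$ almost everywhere in $U$. Thus $\max(u_\epsilon-u',0)$ is constant. Since it vanishes on $\partial D$, the set $U$ is empty.
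\end{proof}

\section{Existence of surfaces with prescribed area measure}\label{existence}

\begin{theorem}\label{exist}
Let $\Gamma$ be admissible and let $f:\Omega_l(\Gamma)\to[0,1]$ be continuous. There is a past-convex surface $S$ with $\partial S=\Gamma$ and $f_S=f$.
\end{theorem}
\begin{proof}
Let $\mathcal F$ be the set of past-convex surfaces with boundary $\Gamma$ and with $f_S\le f$ almost everywhere.

\emph{Step 1: The set $\mathcal F$ is nonempty and compact.}
Compactness follows from Lemma \ref{limits} and Proposition \ref{continuity}. Consider
\begin{equation}\label{top}
u_{\max}(m)=\min_a\big(\gamma(a)+d(m,e^{ia})\big)\,,
\end{equation}
whose graph is the future boundary of the domain of dependence. Each function $d(m,e^{ia})=\pi/2+\arcsin(-e^{ia}\cdot m)$ is a uniform limit of plane functions and has unit gradient. So $u_{\max}$ is past-convex, with boundary values $\gamma$, and $|Du_{\max}|=1$ almost everywhere. Its graph has zero area, hence belongs to $\mathcal F$.

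Let $S\in\mathcal F$ minimize $\int_Du$. Suppose by contradiction that $f_S<f$ on a set of positive measure.

\emph{Step 2: A smooth cap of density less than $f$ touches $S$ from above.}
By Proposition \ref{jacobian}, some chart has a regular point $\omega_0=\zeta_0+\kappa_0$, with left projection $x_0\in\Omega_l(\Gamma)$, at which $J+J^*>0$ and $J/(J+J^*)<f(x_0)$. In particular $J^*>0$, so $A$ has eigenvalues $a_1,a_2\in(0,1]$. Let $H$ be symmetric, with the same eigenvectors as $A$ and with eigenvalues $h_j>0$ such that $h_j/(1+h_j)<a_j$. If $h_j/(1+h_j)$ is close enough to $a_j$, then \eqref{J} gives, at $\omega_0$,
\begin{equation}\label{cap}
\frac{G}{G+G^*\det H}<f\circ\pi_l\,.
\end{equation}
Write $e=\zeta-\zeta_0$, with components $e_j$ in the eigenbasis. By \eqref{moreau}, $v(\zeta)\ge M(\omega)-|\omega-\zeta|^2/2$ for every $\omega$. Taking $\omega=\omega_0+(I+H)e$ and expanding $M$ at $\omega_0$, we obtain
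$$v(\zeta)\ge v(\zeta_0)+\kappa_0\cdot e+\tfrac12\sum_j\big(a_j(1+h_j)^2-h_j^2\big)e_j^2+o(|e|^2)\,.$$
Here $a_j(1+h_j)^2-h_j^2>h_j$. We can therefore choose a small closed disc $\Delta$ centered at $\zeta_0$, and then a small $\delta>0$, so that
$$w(\zeta)=v(\zeta_0)+\kappa_0\cdot e+\tfrac12He\cdot e+\delta$$
satisfies $w<v$ on $\partial\Delta$. By continuity, we can also arrange that the graph of $-w$ over $\Delta$ is spacelike, and that its tangent frames project into $\Omega_l(\Gamma)$ and satisfy \eqref{cap}. The open set $W=\{\zeta\in\Delta:w>v\}$ contains $\zeta_0$.

\emph{Step 3: Cutting $S$ along the cap gives a lower element of $\mathcal F$.}
Let $\ell$ be the affine function tangent to $w$ at a point $\zeta_1\in W$. Then $\ell\le w$. The point $q_1$ of $S$ over $\zeta_1$ is strictly above the plane $s=-\ell$, while the points of $S$ over $\partial\Delta$ are strictly below it. Suppose that a point $q\in S\cap X$, not over $\Delta$, were weakly above this plane. Then $[q_1,q]$ would pass over $\partial\Delta$ strictly above $S$, against Lemma \ref{segment}. So the plane lies above the whole part of $S$ which is not over $\Delta$.

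Let $S'$ be the lower envelope of $S$ and of all these planes. It is past-convex, it has boundary $\Gamma$, and it is obtained from $S$ by replacing the graph of $-v$ over $W$ by that of $-w$.

At the frames of the cap, $f_{S'}\circ\pi_l<f\circ\pi_l$ by \eqref{smooth} and \eqref{cap}. Almost every other frame of $S'$, with respect to area, is a tangent frame at a point of $S\cap S'$, and so also belongs to $\Nb(S)$. On common frames the Lipschitz maps $\kappa(\omega)$ of the two surfaces agree. Hence their derivatives agree almost everywhere there, and so do the ratios \eqref{density}. We conclude that $f_{S'}\le f$ holds $\mu_{S'}$-almost everywhere, and therefore almost everywhere. Thus $S'\in\mathcal F$, which contradicts the choice of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $S\mapsto f_S$ is well defined by Proposition \ref{jacobian} and continuous by Proposition \ref{continuity}. Theorem \ref{compare} gives the last assertion of the theorem, and injectivity. The domain of the map is compact. Its image is therefore closed, and it contains all continuous functions with values in $[0,1]$, by Theorem \ref{exist}. These are weak* dense in the target. So the map is a continuous bijection between compact Hausdorff spaces, hence a homeomorphism.
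\end{proof}

By Theorem \ref{compare}, the solution for $f\equiv1$ lies weakly below every past-convex surface with boundary $\Gamma$. It is thus the future boundary of the convex hull.

\section{Regularity of the solutions}\label{regularity}

We use two classical results on the Monge--Amp\`ere equation, understood in the sense of Alexandrov; see \cite{Fig}. The first is due to Alexandrov \cite{Alex}: a convex function of two variables with $\det D^2v\ge c>0$ is strictly convex. The second is due to Caffarelli \cite{Caf90,Caf91}: a strictly convex solution of $\det D^2v=\rho$, with $\rho$ between two positive constants, is locally $C^{1,\beta}$ for some $\beta>0$, and is locally $C^{2,\beta}$ if $\rho$ is also $C^\beta$. On a compactly contained section, the interior estimates depend only on the bounds on $\rho$ and on the size and shape of the section.

\begin{proof}[Proof of Theorem \ref{regular}]
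Write $f=f_S$. By \eqref{density}, for almost every $\omega$ projecting to $\Omega_l(\Gamma)$,
\begin{equation}\label{MA}
(f\circ\pi_l)\,G^*\det A=(1-f\circ\pi_l)\,G\det(I-A)\,.
\end{equation}
Hence every frame projecting to $O$ has a neighborhood in $\Nb(S)$ with the following property:
\begin{itemize}
\item[$(*)$] for its Borel subsets $F$, the Lebesgue measures of $\zeta(F)$ and $\kappa(F)$ are comparable, with uniform constants.
\end{itemize}
Let $v^*$ denote the Legendre transform of $v$, the latter being restricted to a closed disc as in Section \ref{measure}. Passing from $v$ to $v^*$ exchanges $\zeta$ and $\kappa$, and preserves $(*)$.

Say that $S$ has an \emph{edge} along a geodesic $L$ if $\sigma=S\cap L$ is a nontrivial interval and $L$ lies in at least two spacelike support planes. The future unit normals to $L$ form a geodesic $L^*\subset L^\perp$. Those of support planes form a closed interval $\sigma^*\subseteq L^*$. We call the elements of the rectangle $\sigma\times\sigma^*\subseteq\Nb(S)$ the frames of the edge.

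\emph{Step 1: No frame of an edge projects to $O$.}
Suppose that such a frame $(p,N)$ has projection $x\in O$. Since $x$ acts on $\Pi$ by a quarter turn, $xL=L^*$. The line $\{(q,xq):q\in L\}$ meets $\sigma\times\sigma^*$ in a compact set, by Lemma \ref{infinity}(1). So it meets the boundary of the rectangle. Near the meeting point we find a boundary frame which is not a corner and which still projects to $O$.

Take the chart at this frame, with $L$ as the $\zeta_2$-axis, so that $v\ge0$. Suppose first that its base point is interior to $\sigma$ and that its normal is an endpoint of $\sigma^*$. Then $v(0,\zeta_2)=0$ for small $\zeta_2$. After changing the sign of $\zeta_1$ if necessary, $\partial v(0)\subseteq\{(\kappa_1,0):\kappa_1\le0\}$.

At points near $0$ with $\zeta_1>0$, subgradients satisfy $\kappa_1\ge0$, by convexity. As the point tends to $0$ they accumulate in $\partial v(0)$, and so they tend to $0$. By $(*)$, $\det D^2v\ge c>0$ on a small half-disc $\{\zeta_1>0\}$. The function $v(|\zeta_1|,\zeta_2)$ is then convex, satisfies the same inequality on a full disc, and vanishes on a diameter. This contradicts Alexandrov's theorem.

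In the other case, the normal is interior to $\sigma^*$ and the base point is an endpoint of $\sigma$. Then $v^*(\kappa_1,0)=0$ for small $\kappa_1$, and $\partial v^*(0)$ is a segment of the $\zeta_2$-axis ending at $0$. The same argument applies to $v^*$.

\emph{Step 2: Strict convexity and differentiability.}
Take the chart at a frame projecting to $O$. Suppose that $\{v=0\}$ contains a segment issuing from $0$. Let $\zeta'$ be an interior point of the segment, so close to $0$ that the frame $(\zeta',0)$ projects to $O$. Every support plane at $\zeta'$ contains the segment. Hence $\partial v(\zeta')=\{0\}$, since otherwise $(\zeta',0)$ would be a frame of an edge. Subgradients near $\zeta'$ are then close to $0$, and $(*)$ contradicts Alexandrov's theorem. So $\partial v^*(0)=\{v=0\}=\{0\}$. The same argument for $v^*$ gives $\partial v(0)=\{0\}$.

In particular, all support planes at points near $0$ are spacelike, and their frames project to $O$. The part of $S$ under consideration is thus open, $C^1$, spacelike and strictly convex. By Step 1 and Proposition \ref{onto}, $\pi_l$ maps it bijectively onto $O$. The inverse is continuous by Lemma \ref{infinity}(1).

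\emph{Step 3: Higher regularity.}
By \eqref{MA}, $v$ is an Alexandrov solution of
\begin{equation}\label{equation}
\det D^2v=\frac G{G^*}\Big(\frac1{f\circ\pi_l}-1\Big)\,,
\end{equation}
where $G$, $G^*$ and $\pi_l$ are smooth functions of $(\zeta,v,Dv)$. Hence $v$ is $C^{1,\beta}$. If $f$ is H\"older, so is the right-hand side, and $v$ has H\"older second derivatives. If $f$ is smooth, Schauder theory shows that $v$ is smooth.
\end{proof}

\begin{remark}
Suppose that $\Gamma$ is the graph of a homeomorphism and that $f_S\ge c$, with $0<c<1$. Then $S$ has no lightlike support plane. Indeed, if $c'+d(\cdot,e^{ia})$ touches $u$ from above at $m\in D$, then $\gamma(a)=c'$, and $u(m)=u_{\max}(m)$ by \eqref{top}. But by Theorem \ref{compare}, $S$ lies weakly below the surface of curvature $-1/c$ of \cite[Theorem 1.2]{BS}, which is inside the open domain of dependence. Consequently, if $K:\Hyp^2\to(-\infty,-1)$ is smooth and bounded, there is exactly one smooth spacelike past-convex surface with boundary $\Gamma$ and curvature $K\circ\pi_l$.
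\end{remark}

Fix $\Gamma$, and let $\nu_f(x)$ be a support frame, with left projection $x$, of the surface with density $f$. A limit of support frames is a support frame of the limit surface. So Theorem \ref{main} and Lemma \ref{infinity}(1) give
\begin{equation}\label{frames}
f_k\to f\ \text{weak*},\quad x_k\to x\in\Omega_l(\Gamma)\quad\Longrightarrow\quad\nu_{f_k}(x_k)\to\nu_f(x)\,,
\end{equation}
whenever the frame $\nu_f(x)$ is unique. This is the case for almost every $x$.

\begin{proof}[Proof of Corollary \ref{plateau}]
The set $\{0\le f\le1\}$ is convex, and it is compact and metrizable in the weak* topology. By \eqref{frames} and dominated convergence, $f\mapsto-1/(K\circ\nu_f)$ is a continuous map of this set to itself. It has a fixed point $f$, by the Schauder--Tychonoff Theorem. By Lemma \ref{infinity}(1), $f$ is locally bounded away from $0$ and $1$, so Theorem \ref{regular} applies. The right-hand side of \eqref{equation} is now $(-K-1)G/G^*$, a smooth positive function of $(\zeta,v,Dv)$. Smoothness follows as in Step 3, and the curvature is given by \eqref{smooth}.
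\end{proof}

\section{From convex surfaces to slides}\label{slides}

We first write Definition \ref{slide} algebraically. For $g\in\SL(2,\R)$, the function $\la g,\cdot\ra$ does not vanish on $\Hyp^2$ if $g$ is elliptic or parabolic. If $g$ is hyperbolic with positive trace, it vanishes on the oriented axis and is positive on its left. Seen from that side, $g$ translates to the left. So $(E_x)$ is a slide exactly when all the matrices $g=E_x^{-1}E_{x'}$ satisfy $\tr g>0$ and $\la g,x\ra\ge0\ge\la g,x'\ra$. Setting
$$N_x=E_x^{-1}\,,\qquad p_x=-xN_x\,,$$
these conditions become
\begin{equation}\label{axiom}
\la N_x,N_{x'}\ra<0\,,\qquad\la p_{x'},N_x\ra\ge0\qquad(x,x'\in\Hyp^2)\,.
\end{equation}
The frame $(p_x,N_x)$ has projections $x$ and $\Phi(x)$.

\begin{prop}\label{dictionary}
Let $\phi$ be an orientation-preserving homeomorphism of $\partial\Hyp^2$. A family $(E_x)$ is a slide extending $\phi$ if and only if the pairs $(p_x,N_x)$ lift to support frames of a past-convex surface whose boundary is a lift of $gr(\phi)$.
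\end{prop}
\begin{proof}
Suppose that they are support frames. The second inequality of \eqref{axiom} is part of \eqref{quadrant}. For the first, assume that $(p_x,N_x)$ is the standard frame. The point $p_{x'}$ has time $t'\in(-\pi/2,0]$. Since $N_{x'}=(z,w)$ is future-directed, $w$ has an argument in $(t',t'+\pi)$. Moreover $\operatorname{Re}w=-\la p_x,N_{x'}\ra\le0$. So this argument is in $[\pi/2,\pi)$, and $\la N_x,N_{x'}\ra=-\operatorname{Im}w<0$. If $x_k\to\xi\in\partial\Hyp^2$, then $\Phi(x_k)$ leaves every compact set, by the right-hand version of Lemma \ref{infinity}(1). It converges to $\phi(\xi)$ by Lemma \ref{infinity}(2).

Conversely, let $(E_x)$ be a slide extending $\phi$. For $n\in X$, let $\mathcal U(n)$ be the component of $\{\la\cdot,n\ra<0\}$ in $X$ which contains $n$. It projects bijectively onto the corresponding subset of $\SL(2,\R)$. Lift one of the points $N_{x_0}$ to $X$, and lift all the others to $\mathcal U(N_{x_0})$. By \eqref{axiom}, the segment $[N_x,N_{x'}]$ lies in $\mathcal U(N_{x_0})$ and in $\{\la\cdot,N_x\ra<0\}$. Hence $N_{x'}\in\mathcal U(N_x)$ for all $x,x'$.

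Lift $p_x$ as $e^{-\pi x/2}N_x$, and write $T_x=T_{p_x,N_x}$. Then $\mathcal U(N_x)=\{0<T_x<\pi\}$. As $p_{x'}$ is in the past of $N_{x'}$, we have $T_x(p_{x'})<\pi$. By \eqref{axiom}, $\sin T_x(p_{x'})\le0$, and therefore $T_x(p_{x'})\le0$. So the lower envelope $S$ of the planes $\{T_x=0\}$ is a past-convex surface, and each $(p_x,N_x)$ supports it. By Lemma \ref{infinity}(3), $\partial S$ is not a 1-step curve, so it projects to a simple closed curve in $\partial\AdS^3$. By Lemma \ref{infinity}(2), this curve contains $gr(\phi)$, hence equals it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quake}]
Here $\Omega_l=\Omega_r=\Hyp^2$.

(1) Let $S$ be the surface of Proposition \ref{dictionary}. By Proposition \ref{jacobian}, $\Phi$ is an area-preserving bijection up to null sets. For almost every $x$, the frame over $x$ is unique and regular, with $J+J^*>0$. At such a point $x\mapsto(p_x,N_x)$ is continuous, by \eqref{frames}. It is then differentiable there, being a right inverse of $\pi_l$, which has invertible derivative. So $\Phi$ is differentiable at $x$.

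Identify $T_x\Hyp^2$ with $\Pi$ by right multiplication by $p$. From \eqref{dxdy} we get $N\,dy\,N^{-1}=-(dN+R\,dp)p^{-1}$, and so
\begin{equation}\label{b}
b=(R\,dp+dN)(R\,dp-dN)^{-1}\,.
\end{equation}
By the computation in the proof of Proposition \ref{jacobian}, $\det b=1$ and
$$\tr b=2\,\frac{J-J^*}{J+J^*}=2(2f_S-1)\,.$$
Thus $\tr b=2\cos\theta$, where $f_S=\cos^2(\theta/2)$.

(2) Apply Theorem \ref{main} with $f=\cos^2(\theta/2)$, and choose a support frame over each $x$. By Proposition \ref{dictionary} and (1), this gives a slide with angle $\theta$. Two such slides come from surfaces with the same density. After a deck transformation, which changes $E$ at most by a sign, the surfaces have the same boundary. They coincide by Theorem \ref{main}, and so the frames coincide almost everywhere.

(3) By Theorem \ref{regular}, $\pi_l:\Nb(S)\to\Hyp^2$ is a homeomorphism, and $S$ has no edges. By the right-hand versions of Proposition \ref{onto} and Lemma \ref{infinity}(1), $\pi_r$ is a proper bijection, hence a homeomorphism too. If $\theta$ is smooth, then both projections are smooth, with positive absolute Jacobian $J+J^*$.

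(4) By \eqref{b}, it suffices to bound the principal curvatures of $S$. Suppose that they are unbounded along a sequence of support frames. Moving these to the standard frame, we get surfaces $S_k$, given in the chart by functions $v_k$ with $|D^2v_k(0)|\to\infty$. Along a subsequence, $S_k$ converges to a surface $S_\infty$ supported by the standard frame. We may also assume that the densities converge locally uniformly to a H\"older function $f_\infty$, with values in a compact subset of $(0,1)$.

The curves $\partial S_k$ are graphs of uniformly quasisymmetric homeomorphisms. A subsequence of these converges either to a homeomorphism or, away from one point, to a constant \cite[Lemma 9.1]{BS}. In the second case $\partial S_\infty$ would be a 1-step curve, which Lemma \ref{infinity}(3) excludes. So $S_\infty$ has density $f_\infty$ by Proposition \ref{continuity}, and $v_\infty$ is $C^1$ and strictly convex near $0$ by Theorem \ref{regular}.

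For a small fixed $\delta$ and large $k$, the sections $\{v_k<\delta\}$ therefore lie between two fixed small discs. On them, the right-hand side of \eqref{equation} is between fixed positive constants. Caffarelli's estimates give a uniform $C^{1,\beta}$ bound near $0$, hence a uniform H\"older bound for the right-hand side, and finally a bound on $D^2v_k(0)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{closed} and \ref{mix}]
The map $S\mapsto f_S$ is injective, and it is equivariant under the isometries of $\AdS^3$ which preserve $gr(\phi)$, acting on $\Hyp^2$ through their left component. So $S$ is invariant exactly when $f_S$ is. Together with Proposition \ref{dictionary}, this proves Corollary \ref{closed}.

In Corollary \ref{mix}, the densities converge weak* to the constant $\cos^2(\theta/2)$. By Theorem \ref{regular}, the limit surface has a unique frame over every point, so \eqref{frames} gives locally uniform convergence of the associated maps. The limit surface is smooth, with curvature $-1/\cos^2(\theta/2)$, and its associated map is a $\theta$-landslide by \cite{BMS,BS}.
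\end{proof}

\end{document}
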